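# Instantons detect exotic connected sums that are invisible to the Bauer–Furuta invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** The manifolds $E(3)\#E(4)$, $E(5)\#K3$ and $12\,\mathbb{CP}^2\#68\,\overline{\mathbb{CP}}{}^2$ are homeomorphic, and all their Seiberg–Witten and Bauer–Furuta invariants vanish. We prove that they are pairwise non-diffeomorphic, and we give infinitely many similar examples. The invariant used is the bordism class of a three-dimensional $SO(3)$ instanton moduli space, framed relative to the index bundle. On a connected sum this space consists of copies of the gluing group $SO(3)$, and we show that these can represent non-zero torsion classes.

## 1. Introduction

Manifolds denoted $X$, $X_i$ or $Y$ are smooth, closed, oriented, simply connected and four-dimensional. Let $E(n)$ be the simply connected, relatively minimal elliptic surface without multiple fibres that has $b^+=2n-1$ and $b^-=10n-1$. It is spin exactly when $n$ is even, and $E(2)=K3$.

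### Previous results

The Donaldson and Seiberg–Witten invariants vanish on a connected sum of two manifolds with $b^+>0$ [D2, Wi]. Some such sums really are standard: $E(n)\#\mathbb{CP}^2$ and $E(m)\#\overline{E(n)}$ decompose into standard pieces, by Moishezon [M] and Gompf [G].

For sums of elliptic surfaces with their complex orientations, the best result I know is Bauer's [B], which uses the Bauer–Furuta invariant [BF]. A sum of two or three simply connected minimal elliptic surfaces of odd geometric genus determines its summands, and so do certain sums of four. This covers $E(m)\#E(n)$ when $m$ and $n$ are both even. When $m$ is odd, the Bauer–Furuta invariants vanish (Proposition 5.2). To my knowledge, no such sum was known to be exotic.

On the instanton side, Fintushel–Stern [FS1] and Donaldson [D3] introduced torsion invariants. Building on Akbulut–Mrowka–Ruan [AMR], Sasahira [S] constructed an $SO(3)$ version. He showed that it is non-zero on $2\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$, where the monopole invariants vanish. He does not consider exotic smooth structures, and the following problem appears to have remained open.

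> **Problem.** Can Yang–Mills theory distinguish homeomorphic closed simply connected 4-manifolds that the Seiberg–Witten and Bauer–Furuta invariants cannot distinguish?

Recent detections of exotic structures by Khovanov homology [RW] and by Dehn twists [K] concern manifolds with boundary.

### New results

We answer the problem affirmatively. Call a pair of positive integers $(m,n)$ **good** if one of the following holds:

* $m\equiv3$ and $n\equiv0 \pmod 4$;
* $m\equiv5$ and $n\equiv2\pmod 8$;
* $(m,n)\equiv(3,7)$ or $(7,3)\pmod 8$.

**Theorem A.** *Let $(m,n)$ be good and let $X=E(m)\#E(n)$.*

1. *No blow-up $X\#k\overline{\mathbb{CP}}{}^2$, $k\ge0$, has $S^2\times S^2$ or $\mathbb{CP}^2$ as a connected summand. In particular $X$ is not diffeomorphic to $(2m+2n-2)\mathbb{CP}^2\#(10m+10n-2)\overline{\mathbb{CP}}{}^2$.*
2. *If $X$ is diffeomorphic to $E(m')\#E(n')$ with $m',n'\geq1$, then $\{m',n'\}=\{m,n\}$.*
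3. *The Bauer–Furuta invariant of $X$ vanishes for every spin$^c$ structure and both orientations.*

The two manifolds compared in (1) are homeomorphic by Freedman's theorem. The standard one has positive scalar curvature, so its Bauer–Furuta invariants vanish too.

For each $s$, the manifolds $E(4a-1)\#E(4(s+1-a))$, $1\le a\le s$, therefore give $s$ distinct exotic structures on one topological manifold. All of them have vanishing Bauer–Furuta invariants.

Part (1) is a case of a general theorem. Suppose $b^+(X)=2m-1\ge3$, and let $\omega\in H^2(X;\mathbb Z/2)$ be non-zero with $\omega^2\equiv m \pmod 4$. There is then a zero-dimensional moduli space of $SO(3)$ instantons with $w_2=\omega$. Let $q(X,\omega)\in\mathbb Z/2$ be its number of points. This is the degree-zero Donaldson invariant modulo 2.

**Theorem B.** *Let $(m,n)$ be good, with $b^+(X_1)=2m-1$ and $b^+(X_2)=2n-1$. Suppose that $q(X_i,\omega_i)=1$ for some classes $\omega_1,\omega_2$. Then no manifold $X_1\#X_2\#k\overline{\mathbb{CP}}{}^2$, $k\geq 0$, has $S^2\times S^2$ or $\mathbb{CP}^2$ as a connected summand.*

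The method does not decide the other pairs with $m$ odd, such as $E(3)\#E(3)$ and $E(3)\#K3$.

### The idea

We take the central mechanism from [S] and its predecessors [FS1, AMR]. On a connected sum, the moduli space is made of cycles in the gluing group $SO(3)$, counted by Donaldson invariants of the summands. These cycles vanish rationally, but they can survive as torsion in the space of connections.

The cohomology class used in [S] exists only when $\omega=w_2(X)$, which excludes the bundles we need. We therefore detect the gluing group in twisted framed bordism instead of homology. The use of framed bordism follows Bauer and Furuta. Our computation with a disc bundle is modelled on that of Atiyah and Smith for Lie groups [ASm].

## 2. The invariant

An oriented Euclidean rank-3 bundle $V\to X$ is determined by $\omega=w_2(V)$ and $p=p_1(V)[X]$. These are subject only to $p\equiv\omega^2\pmod4$, where $\omega^2$ is the square of any integral lift. We identify $\mathfrak{so}(V)$ with $V$. For a connection $A$, the operator
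$$D_A=d_A^*\oplus d_A^+:\Omega^1(V)\to\Omega^0(V)\oplus\Omega^+(V)$$
has index $-2p-3(1+b^+)$. An instanton is *regular* if $D_A$ is onto; in particular it is then irreducible.

We use the following standard facts for $\omega\ne0$ [DK, Chapter 4].

* There are no flat connections.
* If $b^+\ge1$, all instantons are regular for a generic metric.
* If $b^+\geq2$, a generic path of metrics has no reducible instantons, and its parametrised moduli spaces are cut out transversely.
* Bubbling preserves $\omega$ and lowers the index by a positive multiple of 8.

Now suppose that
$$b^+(X)=2r-4\ge2 .$$
Call $\omega$ **admissible** if $\omega\neq0$, $\omega\ne w_2(X)$ and $\omega^2\equiv3-3r\pmod4$. Let $V$ be the bundle with this $\omega$ and with $p=3-3r$. Then $D_A$ has index 3.

Let $\mathcal B$ be the homotopy quotient of the space of connections on $V$ by its gauge group. Up to homotopy, a map $Z\to\mathcal B$ is a bundle $\mathbb V\to Z\times X$ that is isomorphic to $V$ on each slice, with a family of connections on the slices.

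Reducible connections have infinite codimension, so $\mathcal B$ is weakly equivalent to the space of irreducible connections modulo gauge. Since $\omega\ne w_2(X)$, **the space $\mathcal B$ is simply connected** ([AMR]; see [S, Proposition 2.5]). The operators $D_A$ define a real virtual bundle $T$ of rank 3 over $\mathcal B$.

Let $\Omega(X,\omega)$ be the bordism group of closed 3-manifolds $Z$ equipped with a map $f:Z\to\mathcal B$ and a stable isomorphism $TZ\cong f^*T$. A bordism $W$ carries a stable isomorphism $TW\cong f^*T\oplus\mathbb R$.

Framed manifolds with constant maps give a homomorphism $\pi_3^s\to\Omega(X,\omega)$, well defined up to sign. Let $\nu$ be the image of the standard generator. Thus $j\nu$ is represented by $S^3$, with its bounding framing twisted by $j\in\pi_3(SO)=\mathbb Z$.

Choose a metric for which all instantons with $w_2=\omega$ and index at most 3 are regular. There are then none of negative index. So the moduli space $M$ for $V$ is a closed 3-manifold, and $TM=\ker D=T|_M$. Define
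$$\Phi(X,\omega)=[M]\in\Omega(X,\omega).$$

**Proposition 2.1.** *The class $\Phi(X,\omega)$ is independent of the metric.*

*Proof.* Join two such metrics by a generic path. The parametrised moduli space $W$ is a 4-manifold. The lower parametrised moduli spaces have dimension at most $-4$, so they are empty and $W$ is compact. The tangent space of $W$ is the kernel of the surjective operator obtained by adding the path parameter to the domain of $D_A$. Hence $TW\cong T\oplus\mathbb R$ stably, compatibly with the identifications at the ends. ∎

Both $\Phi$ and the subgroup $\mathbb Z\nu$ are natural under orientation-preserving diffeomorphisms.

## 3. The order of $\nu$

Put
$$\varepsilon(r)=\begin{cases}8& r\equiv0\pmod 8,\\ 4& r\equiv3\text{ or }4\pmod 8,\\ 1&\text{otherwise.}\end{cases}$$
Listing residues shows that $(m,n)$ is good exactly when $m$ is odd and $\varepsilon(m+n+1)\nmid m-1$.

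**Theorem 3.1.** *If $\omega$ is admissible and $j\nu=0$ in $\Omega(X,\omega)$, then $\varepsilon(r)$ divides $j$.*

*Proof.* Take a null-bordism of the framed sphere representing $j\nu$. Since $\mathcal B$ is simply connected, surgery in the interior makes the null-bordism connected and simply connected. Cap it off with a ball, on which the map to $\mathcal B$ is constant.

We obtain a closed simply connected 4-manifold $N$ and a bundle $\mathbb V\to N\times X$. The class $T+\mathbb R-TN$ is the pull-back of $\pm j$ times a generator of $\widetilde{KO}(S^4)$ by a map of degree one. That generator has $p_1=\pm2$. Therefore
$$w_2(N)=w_2(T),\qquad p_1(T)[N]-3\sigma(N)=\pm2j. \tag{1}$$

Since $H^*(N\times X;\mathbb Z)$ is torsion-free, $\mathbb V=\mathfrak{su}(\mathbb E)$ for a $U(2)$-bundle $\mathbb E$. Let $o_X$ and $o_N$ be the orientation classes, and write
$$c_1(\mathbb E)=c+v,\qquad c_2(\mathbb E)=k\,o_X+y+l\,o_N .$$
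Here $c\in H^2(X)$ lifts $\omega$, $v\in H^2(N)$, $y\in H^2(N)\otimes H^2(X)$, and $k,l\in\mathbb Z$. We identify top-degree classes on $X$, $N$ and $N\times X$ with integers. From $p_1=c_1^2-4c_2$ we get
$$p_1(\mathbb V)=p\,o_X+2\zeta+(v^2-4l)\,o_N,\qquad \zeta=vc-2y,\qquad c^2=p+4k. \tag{2}$$
In particular $c^2\equiv r+1\pmod 2$.

**Step 1: the class $p_1(T)$.** The families index theorem [AS] gives
$$\operatorname{ch}(T\otimes\mathbb C)=\Big(\operatorname{ch}(\mathbb V\otimes\mathbb C)\,\big(-2-(1+b^+)o_X\big)\Big)\big/[X].$$
We have $\operatorname{ch}(\mathbb V\otimes\mathbb C)=3+p_1(\mathbb V)+p_1(\mathbb V)^2/12$, and $\operatorname{ch}_2(T\otimes\mathbb C)=p_1(T)$. Hence
$$p_1(T)=-\tfrac16\big(2p(v^2-4l)+4\zeta^2\big)-(1+b^+)(v^2-4l).$$
Since $3(1+b^+)=-2p-3$, this says that $3p_1(T)=(p+3)(v^2-4l)-2\zeta^2$. Substituting (2) and $p=3-3r$ gives
$$3p_1(T)=(3r-8k)v^2+12(r-2)\,l+8\,vcy-8y^2. \tag{3}$$

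**Step 2: $w_2(T)\equiv rv\pmod 2$.** We compare $D$ with a Dirac operator, in the spirit of [D1].

Choose a spin$^c$ structure on $X$, with first Chern class $K$ and spinor bundles $S^\pm$. Outside a ball $B$, the bundle $S^+$ has a unit section. Clifford multiplication on this section identifies $\Lambda^1$ with $S^-$, and $\Lambda^0\oplus\Lambda^+$ with $S^+$. It identifies the symbol of $D$ with that of the Dirac operator from $S^-$ to $S^+$, regarded as a real operator.

The difference of the two symbol classes in $KR(T^*X)$ therefore comes from $KR(T^*B)\cong\mathbb Z$. By the index theorem for real families [AS],
$$T=I_{\mathbb R}+s\,\mathbb V|_{N\times\{x\}}\quad\text{in }KO(N)$$
for some integer $s$, where $I$ is the complex index of the coupled Dirac operator. Comparing ranks shows that $s$ is odd. The complex index theorem gives
$$c_1(I)=\pm\tfrac12\big(Kp_1(\mathbb V)\big)/[X]=\pm(K\zeta)/[X].$$
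Modulo 2 this equals $(K\cdot c)v\equiv c^2v\equiv(r+1)v$. Since $w_2(\mathbb V|_{N\times\{x\}})\equiv v$, the claim follows. By (1), we also have $w_2(N)\equiv rv$.

**Step 3: a Wu relation.** As $\mathbb E$ has rank two, $Sq^2c_2\equiv c_1c_2\pmod2$. Compare the components in $H^4(N)\otimes H^2(X)$.

If $y=\sum a_i\otimes e_i$, the left side gives $\sum a_i^2\otimes e_i\equiv w_2(N)y\equiv rvy$. The right side gives $vy+l\,o_Nc$. Thus
$$l\,o_Nc\equiv(r+1)\,vy\pmod2. \tag{4}$$

**Step 4: the case $4\mid r$.** Here $N$ is spin. So $v^2$ and $y^2$ are even, and $16\mid\sigma(N)$ by Rokhlin's theorem. Since $c^2$ is odd, multiplying (4) by $c$ gives $l\equiv vcy\pmod2$. Then (3) gives
$$3p_1(T)\equiv3rv^2+8(l+vcy)\equiv3rv^2\pmod{16}.$$
By (1), $\pm j\equiv r\cdot(v^2/2)\pmod8$. Hence $\gcd(r,8)=\varepsilon(r)$ divides $j$.

**Step 5: the case $r\equiv3\pmod8$.** Since $c\not\equiv0\pmod2$, relation (4) shows that $l$ is even. Then (3) gives $p_1(T)\equiv rv^2\pmod8$. The class $v$ is characteristic on $N$, so $v^2\equiv\sigma(N)\pmod8$. By (1),
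$$\pm2j\equiv(r-3)\sigma(N)\equiv0\pmod8 .$$
Hence $4\mid j$. ∎

## 4. The connected sum formula

Let $X=X_1\#X_2$, with $b^+(X_1)=2m-1$ and $b^+(X_2)=2n-1$, where $m,n\ge1$. Then $r=m+n+1$.

**Theorem 4.1.** *Let $\omega=\omega_1+\omega_2$ be admissible, with both $\omega_i\in H^2(X_i;\mathbb Z/2)$ non-zero.*

*(a) If $\omega_1^2\not\equiv m\pmod4$, then $\Phi(X,\omega)=0$.*

*(b) Suppose that $m$ is odd and that $\omega_1$ has an integral lift of square $-3m$. Let $M_i$ be the zero-dimensional moduli space of $(X_i,\omega_i)$ for a generic metric. Then*
$$\Phi(X,\omega)=\ell\,(m-1)\,\nu\quad\text{for some integer }\ \ell\equiv\#M_1\cdot\#M_2\pmod2 .$$

### 4.1. The moduli space for a long neck

Choose metrics on the $X_i$ that are flat near points $x_i$ and generic elsewhere. Let $\hat X_i$ be $X_i\setminus\{x_i\}$ with a conformally equivalent metric having an end $[0,\infty)\times S^3$, with coordinate $t_i$. Form $X_L\cong X$ by the identification $t_1+t_2=2L$, and put $t=t_1$ on the neck. Constants $C$ below are independent of $L$.

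Consider instantons on $X_L$ with $w_2=\omega$ and index $d\le3$, where $L\to\infty$. A subsequence converges weakly to instantons $A_i$ on $X_i$ with $w_2=\omega_i$. These are regular, so their indices satisfy $d_i\geq0$. Also $d_1+d_2+3\le d$, with equality only if no energy is lost.

Hence $d=3$, $d_1=d_2=0$, and no energy is lost. Since $d_1=0$ requires $\omega_1^2\equiv-3m\equiv m\pmod4$, this proves (a).

For (b), fix $[A_i]\in M_i$ and trivialise the bundles $V_i$ over the ends in radial gauge. Then $A_i=O(e^{-2t_i})$. Cut off $A_i$ within a bounded distance of $t_i=L$, so that it is the product connection for $t_i\ge L-1$. Gluing the end of $V_1$ to that of $V_2$ by $\rho\in SO(3)$ gives a connection $A'_\rho$ on $X_L$. We use the standard gluing theorem [DK, §§7.2–7.3] in the following form.

**(G)** *For large $L$, all instantons in $M$ are regular, and $M$ is a disjoint union of copies of $SO(3)$ indexed by $M_1\times M_2$. Each copy is smoothly parametrised by $\rho\mapsto[A_\rho]$, where $A_\rho=A'_\rho+b_\rho$ and $\|b_\rho\|_{L^4}\le Ce^{-2L}$.*

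We also need the derivative along the path $\rho\exp(s\xi)$, for $\xi\in\mathfrak{so}(3)=\mathbb R^3$. Identify the glued bundles along this path by gauge transformations in the middle of the neck. In the trivialisation of $V_1$ we then have
$$\partial_sA'=\pm\chi(t)\,\xi\,dt,\qquad\|\partial_sb\|_{L^4}\le Ce^{-2L}|\xi|, \tag{5}$$
where $\chi$ is a bump function of integral 1 supported in $|t-L|<1$.

To see the estimate, recall that $b=Q\phi$, where $Q:L^2\to L^4$ is the spliced right inverse of $d^+_{A'}$ and
$$\phi+(Q\phi\wedge Q\phi)^+=-F^+_{A'},\qquad \|\phi\|_{L^2}\le Ce^{-2L}.$$
Changing $s$ conjugates the pieces from which $Q$ is built by gauge transformations with bounded $s$-derivative. So $Q$ and $\partial_sQ$ are uniformly bounded. The term $F^+_{A'}$ does not depend on $s$. Differentiating the equation gives $\|\partial_s\phi\|_{L^2}\le C|\xi|\,\|\phi\|_{L^2}^2$, and (5) follows.

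It now suffices to show that each copy of $SO(3)$ represents $\pm(m-1)\nu$.

### 4.2. Linear theory

On the cylinder, with the product connection, $D$ has the form $\partial_t+H$ with $H$ self-adjoint. The kernel of $H$ corresponds to the constant forms $\xi\,dt$. All other eigenvalues have absolute value at least $\sqrt3$.

Consider $D:L^2_1\to L^2$ on $\hat X_i$ in weighted spaces. We use two standard facts [D4, Chapter 3].

* With weight $e^{\delta t_i}$, $0<\delta\le1$, which forces decay, $D$ is Fredholm with the same index as on $X_i$.
* With weight $e^{-\delta t_i}$, the index is larger by the rank of the coefficient bundle.

For $A_i$, the operator with a decaying weight is invertible. Indeed, it has index zero. A cokernel element $(f,\psi)$ satisfies $d_{A_i}f+d_{A_i}^*\psi=0$ and converges exponentially to a constant $(f_\infty,0)$. Then $d_{A_i}^*d_{A_i}f=0$, so integration by parts and irreducibility give $f=0$. Now $\psi$ is a closed self-dual $L^2$ form. By conformal invariance it extends over $X_i$, and it vanishes because $A_i$ is regular.

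Consequently, for each $\xi\in\mathbb R^3$ there is a unique solution $a_i(\xi)$ of $D_{A_i}a=0$ with $a_i(\xi)-\xi\,dt\in e^{-t_i}L^2_1$ on the end.

Fix $\delta=1/10$. Let $\mathcal D_1$ denote the operator on $\hat X_1$ with weight $e^{-\delta t_1}$, and $\mathcal D_2$ the operator on $\hat X_2$ with weight $e^{\delta t_2}$. At $A_2$, the operator $\mathcal D_2$ is invertible. At $A_1$, the operator $\mathcal D_1$ is onto, with kernel $\{a_1(\xi)\}$.

Up to a constant factor, the two weights fit together to give the weight $e^{-\delta t}$ on $X_L$, extended by constants off the neck. Conjugating by this weight makes the operator on the cross-section invertible. The linear gluing theorem [D4, §3.3], whose estimates are uniform over compact families, therefore gives the following.

**(L)** *Take a compact family of connections on $\hat X_1$ that are $O(e^{-2t_1})$ on the end, and glue them to $A_2$. Stabilise $\mathcal D_1$ by a finite-dimensional bundle of compactly supported sections so that it is onto. For large $L$, the stabilised glued operators are onto, with right inverses bounded uniformly in the weighted norms. Cutting off and projecting identifies the kernels. In particular, the index bundle of the glued family is identified with $\operatorname{ind}\mathcal D_1$.*

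Perturbing the glued connections by forms of small $L^4$ norm changes the operators by a small operator norm. Such perturbations do not affect (L).

### 4.3. The framing of the gluing group

By (L), the forms $a_1(\xi)$ give a trivialisation of the bundle $\ker D_{A_\rho}=T_\rho SO(3)$.

**Lemma 4.2.** *For large $L$, this trivialisation is homotopic to a left-invariant framing of $SO(3)$.*

*Proof.* Splice $a_1(\xi)$ and $a_2(\rho\xi)$ to a form $\alpha_\rho(\xi)$ on $X_L$ that equals $\xi\,dt$ on $|t-L|\le1$. The decay estimates and (G) give
$$\|D_{A_\rho}\alpha_\rho(\xi)\|_{L^2}\le Ce^{-L}|\xi|.$$
The weighted and unweighted norms differ by a factor of at most $Ce^{2\delta L}$. So the right inverse in (L) corrects $\alpha_\rho(\xi)$ to an element $\kappa_\rho(\xi)\in\ker D_{A_\rho}$ with
$$\|\kappa_\rho(\xi)-\alpha_\rho(\xi)\|_{L^2_1}\le Ce^{(2\delta-1)L}|\xi|,\qquad \|\kappa_\rho(\xi)\|_{L^2}\le CL^{1/2}|\xi|. \tag{6}$$
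In the weighted norm, $\kappa_\rho(\xi)$ differs from the cut-off of $a_1(\xi)$ by $O(e^{-\delta L})|\xi|$. Hence $\kappa$ represents the trivialisation in the statement.

Let $\tau_\rho(\xi)\in\ker D_{A_\rho}$ be the tangent vector to the path $\rho\exp(\pm s\xi)$, with the sign chosen to make the sign in (5) positive. This is a left-invariant framing. It is the $L^2$ projection of $\chi\,\xi\,dt+\partial_sb$ to the kernel. By (5) and (6),
$$\langle\tau_\rho(\xi),\kappa_\rho(\xi)\rangle_{L^2}=\big(\operatorname{vol}(S^3)+o(1)\big)|\xi|^2,$$
uniformly in $\rho$.

For $\xi\ne0$, every convex combination of $\tau_\rho(\xi)$ and $\kappa_\rho(\xi)$ thus pairs positively with $\kappa_\rho(\xi)$. So the linear homotopy from $\tau$ to $\kappa$ consists of framings. ∎

### 4.4. A bordism to a framed sphere

By the hypothesis of (b) and the classification of bundles, $V_1\cong\mathbb R\oplus\Lambda$ for a complex line bundle $\Lambda$. Choose the splitting to be constant over the end. The circle $S^1$ acts on $V_1$ by rotating $\Lambda$, and over the end it acts as a subgroup $SO(2)\subset SO(3)$.

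Let $B_0$ be an $S^1$-invariant connection that is the product connection over the end. It need not be an instanton. Choose a cut-off function $\beta$ that equals 0 near 0 and 1 near 1. For $z=se^{i\theta}$ in the unit disc $\Delta$, put
$$B_z=(1-\beta(s))B_0+\beta(s)\,e^{i\theta}\!\cdot A_1 .$$
This is an $S^1$-equivariant family with $B_1=A_1$.

Gluing $B_z$ to $A_2$ by $\rho$ gives a family of connections on $X_L$. It is equivariant for the free action $u\cdot(\rho,z)=(\rho u^{-1},uz)$, so it defines a map to $\mathcal B$ from
$$Z=(SO(3)\times\Delta)/S^1 .$$
The manifold $Z$ is a disc bundle over $S^2$ with Euler number $\pm2$. Its boundary is $SO(3)\times\{1\}$, where the family is $A'_\rho$. After adding $b_\rho$, tapered off in a collar, the map $Z\to\mathcal B$ extends the map on our component of $M$.

The isomorphism $TM\cong T|_M$ defines a relative class
$$\gamma=T+\mathbb R-TZ\in KO(Z,\partial Z).$$
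We compute it equivariantly. Restriction to the origin,
$$KO_{S^1}(\Delta,\partial\Delta)\to RO(S^1),$$
is injective. This follows from the exact sequence of the pair, because $KO^{-1}_{S^1}(\Delta)\to KO^{-1}_{S^1}(\partial\Delta)=KO^{-1}(\mathrm{pt})$ is onto.

Pulling back to $SO(3)\times\Delta$ and dividing by $S^1$ maps $KO_{S^1}(\Delta,\partial\Delta)$ to $KO(Z,\partial Z)$. Let $\mathbb C$ be the standard representation of $S^1$. Let $\lambda\in KO(Z,\partial Z)$ be the image of $\mathbb C-\mathbb R^2$, trivialised over $\partial\Delta$ by the section $z$.

**Lemma 4.3.** $\gamma=(m-1)\lambda$.

*Proof.* Trivialise $T$ over $\partial Z$ by the left-invariant framing. Trivialise $TZ$ there by the same framing together with the radial vector. Then $\gamma=(T-\mathbb R^3)-(TZ-\mathbb R^4)$ as relative classes.

By (L) and Lemma 4.2, the class $T-\mathbb R^3$ comes from the equivariant class $\operatorname{ind}\mathcal D_1(B_z)-\mathbb R^3$ on $\Delta$. Its boundary trivialisation is the equivariant extension of $\xi\mapsto a_1(\xi)$.

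At the origin the operator splits according to $\mathbb R\oplus\Lambda$. On the closed manifold $X_1$, the first summand has index $-(1+b^+(X_1))=-2m$. The total index is zero, so the second summand has complex index $m$. The weight $e^{-\delta t_1}$ adds $\mathbb R\oplus\mathbb C$. The restriction to the origin is therefore
$$(m+1)\mathbb C-(2m-1)\mathbb R-3\mathbb R=(m+1)(\mathbb C-\mathbb R^2).$$
Hence $T-\mathbb R^3=(m+1)\lambda$.

In the left trivialisation of $TSO(3)$, neither the vector field generating the circle action nor the boundary framing depends on $\rho$. So $TZ-\mathbb R^4$ also comes from $KO_{S^1}(\Delta,\partial\Delta)$. Its restriction to the origin is
$$\mathfrak{so}(3)/\mathfrak{so}(2)+\mathbb C-\mathbb R^4=2(\mathbb C-\mathbb R^2).$$
Hence $TZ-\mathbb R^4=2\lambda$. Subtracting gives the lemma. ∎

Let $U\in H^2(Z,\partial Z)$ be the Thom class. Then $w_2(\lambda)\equiv U\pmod 2$, and $p_1(\lambda)=U^2$ evaluates to $\pm2$. Since $m$ is odd,
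$$w_2(\gamma)=0,\qquad p_1(\gamma)[Z,\partial Z]=\pm2(m-1).$$
The space $Z/\partial Z$ has one cell in each of the dimensions 0, 2 and 4. So $\gamma$ is the pull-back of $\pm(m-1)$ times a generator of $\widetilde{KO}(S^4)$.

Equivalently, the stable isomorphism $TZ\cong T\oplus\mathbb R$ extends from $\partial Z$ over the complement of a ball. The obstruction on that ball is $\pm(m-1)\in\pi_3(SO)$. We may take the map to $\mathcal B$ to be constant on the ball. Its complement is then a bordism from our component of $M$ to $\pm(m-1)\nu$.

Summing over $M_1\times M_2$ proves Theorem 4.1. ∎

## 5. Proofs of the main theorems

**Lemma 5.1.** *Suppose that $X_1$ has odd intersection form, with $b^+\geq1$ and $b^-\ge2$, and that $\omega_1\ne0,w_2(X_1)$. Then $\omega_1$ pairs non-trivially with some hyperbolic plane $H\subset H^2(X_1;\mathbb Z)$. Moreover, every integer congruent to $\omega_1^2$ modulo 4 is the square of an integral lift of $\omega_1$.*

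*Proof.* Diagonalise the form. The pairing with $\omega_1$ is not constant on the basis. So there are basis vectors $h,e$ with $h^2=1$, $e^2=-1$ and $\omega_1\cdot(h+e)=1$. Let $e'$ be another basis vector of square $-1$. Then $f=h+e$ and $h+e'$ span the required hyperbolic plane.

Adding an even multiple of $h$ to any lift gives a lift $c$ with $c\cdot f=1$. Then $(c+2jf)^2=c^2+4j$. ∎

### Proof of Theorem B

Suppose that $X_1\#X_2\#k\overline{\mathbb{CP}}{}^2$ has one of the stated summands. Replace $X_1$ by $X_1\#(k+2)\overline{\mathbb{CP}}{}^2$, and extend $\omega_1$ by zero. By the blow-up formula [FS3], $q(X_1,\omega_1)$ is unchanged. The class $\omega_1$ is now non-characteristic, so Lemma 5.1 applies.

Put $X=X_1\#X_2$ and $\omega=\omega_1+\omega_2$, which is admissible. By Lemma 5.1 and Theorem 4.1(b), $\Phi(X,\omega)=\ell(m-1)\nu$ with $\ell$ odd. Since $(m,n)$ is good, Theorem 3.1 gives
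$$\Phi(X,\omega)\ne0 .$$

On the other hand, $\mathbb{CP}^2\#2\overline{\mathbb{CP}}{}^2\cong(S^2\times S^2)\#\overline{\mathbb{CP}}{}^2$. So in either case $X\cong(S^2\times S^2)\#Y$ for some $Y$.

Let $H$ be the plane from Lemma 5.1. Its complement $H^\perp\subset H^2(X;\mathbb Z)$ and the form of $Y$ are odd and indefinite, with the same rank and signature. They are therefore isomorphic, and some isometry of $H^2(X;\mathbb Z)$ carries $H$ to $H^2(S^2\times S^2)$.

By Wall's theorem [Wa], when $Y$ is indefinite every isometry of the form of $(S^2\times S^2)\#Y$ is induced by a diffeomorphism. We may thus choose the decomposition so that $H=H^2(S^2\times S^2)$.

Then $\omega$ is non-zero on $S^2\times S^2$. It is also non-zero on $Y$, because $\omega_2\neq0$. Its component on $S^2\times S^2$ has even square. Theorem 4.1(a), applied with $S^2\times S^2$ as the first summand, gives $\Phi(X,\omega)=0$. This is a contradiction. ∎

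### Proof of Theorem A(1)

Let $F$ and $\Sigma$ be the classes of a fibre and a section of $E(k)$, $k\geq2$. Thus $F^2=0$, $F\cdot\Sigma=1$ and $\Sigma^2=-k$. The Donaldson series of $E(k)$ is
$$e^{Q/2}\sinh^{k-2}F=e^{Q/2}\sum a_se^{K_s},$$
where $Q$ is the intersection form. The series for a bundle with $w_2\equiv c$ is obtained by multiplying $a_s$ by $(-1)^{(c^2+K_s\cdot c)/2}$ [KM, FS2].

Up to sign, this leaves $\sinh^{k-2}F$ unchanged if $c\cdot F$ is even, and replaces it by $\cosh^{k-2}F$ if $c\cdot F$ is odd. Taking constant terms, the set $S_k$ of classes $\omega$ with $q(E(k),\omega)=1$ is
$$S_2=\{\omega:\omega^2\equiv2 \bmod 4\},\qquad S_k=\{\omega:\omega^2\equiv k\bmod4,\ \omega\cdot F=1\}\quad(k\ge3). \tag{7}$$
It contains $\Sigma+kF$, so Theorem B applies. ∎

### Proof of Theorem A(2)

Euler characteristics give $m+n=m'+n'$. The diffeomorphism preserves orientation, because both signatures are negative. Since $X$ is not spin, we may assume that $m'$ is odd, and that $m'=1$ if either of $m',n'$ equals 1.

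Let $2^s$ be the least power of 2 that fails to divide at least one of $m-1$ and $m'-1$. It divides $\varepsilon(r)$, $2(m-1)$ and $2(m'-1)$. Interchanging the two pairs if necessary, assume that $2^s\nmid m-1$. The set
$$S=\{\omega\text{ admissible}:\Phi(X,\omega)\notin2^s\mathbb Z\nu\}\subset H^2(X;\mathbb Z/2)$$
depends only on the smooth manifold $X$.

**Determining $S$.** On $E(k)$ with $k$ odd, a class of odd square is neither zero nor characteristic, so Lemma 5.1 applies to it. Theorems 3.1 and 4.1 then show that $S$ agrees with $S_m\times S_n$ outside the two subspaces on which a component of $\omega$ vanishes.

Likewise, outside two other subspaces, $S$ agrees with a set $S'$. Here $S'$ is empty if $2^s\mid m'-1$, and $S'=S_{m'}\times S_{n'}$ otherwise.

All four subspaces have codimension at least 10. So $S_m\times S_n$ and $S'$ differ on at most a fraction $2^{-8}$ of all classes.

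The lattice $\langle F,\Sigma\rangle^\perp\subset H^2(E(k);\mathbb Z)$ is even and unimodular of rank $12k-4$. For $k\ge3$, (7) becomes
$$S_k=\{\Sigma+aF+u:\ u\in\langle F,\Sigma\rangle^\perp\otimes\mathbb Z/2,\ \ a\equiv k+u^2/2 \bmod 2\}. \tag{8}$$
So the indicator function of $S_k$ is a polynomial over $\mathbb F_2$ of degree at most 3. That of $S_2$ is the quadratic form $\omega^2/2$.

The indicator functions of $S_m\times S_n$ and $S'$ therefore have degree at most 6. A non-zero polynomial function of degree at most 6 over $\mathbb F_2$ is non-zero on at least a fraction $2^{-6}$ of all points (the Reed–Muller bound). Hence $S'=S_m\times S_n$. In particular $S'$ is non-empty, and
$$S_m\times S_n=S_{m'}\times S_{n'}.$$

**Recovering $m$ and $n$.** For a non-empty subset $R$ of an $\mathbb F_2$-vector space, consider the numbers
$$\Big|\frac1{|R|}\sum_{\omega\in R}(-1)^{\phi(\omega)}\Big|$$
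as $\phi$ ranges over linear functionals. Let $\mathrm{bias}(R)$ be the largest of these numbers that is less than 1.

The Gauss sum of a nondegenerate quadratic form on $\mathbb F_2^{2g}$ has absolute value $2^g$, and this remains true after adding a linear function. By (8), $\mathrm{bias}(S_k)=2^{2-6k}$ for $k\ge3$.

For $k=2$ we have $|S_2|=2^{21}\pm2^{10}$, and each non-zero $\phi$ gives a sum of absolute value $2^{10}$. So $\mathrm{bias}(S_2)=1/(2^{11}\pm1)>2^{-16}$.

Thus $\mathrm{bias}(S_k)$ strictly decreases with $k$. The displayed averages multiply under products, so
$$\mathrm{bias}(S_m\times S_n)=\mathrm{bias}(S_{\min(m,n)}).$$
Therefore $\min(m,n)=\min(m',n')$. Together with $m+n=m'+n'$, this proves (2). ∎

### Proof of Theorem A(3)

**Proposition 5.2.** *If $m\ge3$ is odd and $n\ge2$, all Bauer–Furuta invariants of $E(m)\#E(n)$ vanish, for both orientations.*

*Proof.* The invariant of a connected sum is the smash product of the $S^1$-equivariant invariants of the summands [B, Theorem 1.1].

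On $E(k)$, $k\geq 2$, use a Kähler metric and perturb the equations by a generic holomorphic 2-form. Solutions then exist only when $c_1$ is a multiple of $F$ [Wi]. The invariant vanishes for all other spin$^c$ structures. The remaining ones have expected dimension zero, and so come from almost complex structures.

Take such spin$^c$ structures on both summands. Since $b^+(E(m))\equiv1\pmod4$, the invariant $\mu$ of $E(m)$ is non-equivariantly zero in $\pi_1^s$ [B, Proposition 4.4].

The map representing the invariant of $E(n)$ can be made transverse to a fixed point whose preimage is a finite union of free orbits. Up to homotopy it therefore factors through a wedge of spaces $S^1_+\wedge S^a$. The equivariant class of $\mathrm{id}_{S^1_+}\wedge\mu$ depends only on the non-equivariant class of $\mu$. So the smash product is zero.

With the opposite orientation, the manifold contains a sphere of square $+2$. Its neighbourhood has $b^+=1$ and carries a metric of positive scalar curvature with a cylindrical end on $\mathbb{RP}^3$. For a small generic perturbation, this piece has no finite-energy solutions. Stretching the neck along $\mathbb{RP}^3$ makes the moduli space empty, so the invariant vanishes. ∎
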